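# Local Push in Almost-Linear Time: Directed PageRank, M-Matrix Complementarity, and Near-Optimal Dynamic Updates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forward Push and Reverse Push may scan the same arc about $1/\alpha$ times, where $\alpha$ is the teleport probability. We show that on every weighted directed graph, their guarantees can be obtained in time almost linear in the number of *distinct* arcs they scan, with polylogarithmic dependence on $1/\alpha$. More generally, we solve linear complementarity problems with a nonsymmetric M-matrix, to high accuracy, in time almost linear in the volume of the solution's support. This gives almost-linear time algorithms for discounted optimal stopping and zero-sum stopping games. It also determines, up to subpolynomial factors, the cost of explicitly maintaining all Personalized PageRank vectors of a dynamic undirected graph.

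## 1. Introduction

### 1.1 Background

Let $M$ be the row-stochastic transition matrix of a directed graph in which vertex $v$ has $d_v\ge1$ out-arcs. Write $d(S)=\sum_{v\in S}d_v$. Personalized PageRank (PPR) is
$$\pi(s,t)=\alpha\,[(I-(1-\alpha)M)^{-1}]_{st}.$$
Following Andersen, Chung and Lang [ACL06], a vector $p\ge0$ is an **$\varepsilon$-approximate PPR vector** for $s$ if
$$\pi(s,\cdot)=p+\sum_vR_v\,\pi(v,\cdot)\qquad\text{with }0\le R\le\varepsilon d .$$
On undirected graphs this implies $0\le\pi(s,\cdot)-p\le\varepsilon d$.

Forward Push computes such a vector in time $O(1/(\alpha\varepsilon))$, although the answer needs only $O(1/\varepsilon)$ entries. Reverse Push [ABC+07] has the same factor $1/\alpha$. Zhang, Lofgren and Goel [ZLG16] analyzed dynamic versions of both algorithms, and their update bounds contain $1/\alpha^2$.

**Undirected graphs.** Fountoulakis and Yang [FY22] asked whether the dependence on $\alpha$ can be reduced. After work in [MWP23, WY26], Cui, Wei and Yang [CWY26] and Zhou [Zho26] obtained $\tilde O(1/(\sqrt\alpha\,\varepsilon))$. Their results also cover high-accuracy $\ell_1$-regularized PageRank. Li, Xu, Yang and Zhou [LXYZ26] then computed approximate PPR in work $\varepsilon^{-1-o(1)}$ on unweighted undirected graphs, assuming idealized exact linear solves.

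**Directed graphs.** The best bounds I know are $O(1/(\alpha\varepsilon))$, and $\tilde O(\varepsilon^{-2})$ by solving one linear system per discovered vertex.

**Complementarity.** Push algorithms approximately solve a linear complementarity problem with an M-matrix. Fast non-local algorithms exist in the symmetric case: nearly linear time for Laplacians [CPW21], and $\tilde O(n^{1/3})$ linear solves for symmetric M-matrices [Vla25]. See also [LST26] on the related scaling problem. In the nonsymmetric case, the best high-accuracy bounds I know use up to $n$ linear solves [Cha70], or about $\sqrt n$ solves by interior point methods [KMNY91].

### 1.2 Main theorem

Let $A\in\mathbb R^{V\times V}$ be nonnegative with spectral radius below 1, so that $I-A$ is a nonsingular M-matrix. We are given an upper bound $K$ on the entries of $(I-A)^{-1}=\sum_{i\ge 0}A^i$. If all row sums, or all column sums, of $A$ are at most $1-\alpha$, then $K=1/\alpha$ works.

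An **instance** consists of $b\in\mathbb R^V$ and $h\in[0,\infty]^V$. Its solution $x^*$ is the unique fixed point of
$$F(x)=\min\{h,\ (b+Ax)_+\},$$
where $y_+=\max\{y,0\}$ and all operations are entrywise. For $h\equiv\infty$ this is the usual linear complementarity problem.

Let $\operatorname{vol}(v)$ be one plus the number of nonzeros in column $v$ of $A$, and extend vol additively to sets. The algorithm is given the list of vertices with $b_v>0$ and $h_v>0$. It can query $b_v$, $h_v$ and $\operatorname{vol}(v)$ in unit time, and read column $v$ in time $\operatorname{vol}(v)$. We count arithmetic operations. Linear systems are solved only approximately, and we account for their errors.

For $0\le x\le h$, define the **residual** and the **excess** by
$$r(x)=b+Ax-x,\qquad e_v(x)=\begin{cases}r_v(x)_+&\text{if }x_v<h_v,\\0&\text{if }x_v=h_v.\end{cases}$$
Call $x$ **legal** if $0\le x\le h$ and $r_v(x)\ge0$ whenever $x_v>0$. We assume $e(0)\ne0$, since otherwise $x^*=0$. Write
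$$\Gamma(N,\lambda)=\lambda^{O(1)}\exp\!\big(O(\sqrt{\log N\,\log\lambda})\big),$$
with logarithms to base 2. For every fixed $\gamma\in(0,1)$ we have $\Gamma(N,\lambda)\le N^\gamma\lambda^{O(1/\gamma)}$. If $\lambda$ is polylogarithmic in $N$, then $\Gamma(N,\lambda)=N^{o(1)}$.

**Theorem 1.** Let $\delta>0$, and put
$$N^*=\operatorname{vol}(\operatorname{supp}x^*),\qquad\lambda=\log\big(4N^*K(1+\|e(0)\|_\infty/\delta)\big).$$
There is a Las Vegas algorithm that returns a legal $x$ with $e(x)\le\delta$ in expected time $N^*\,\Gamma(N^*,\lambda)$. In particular, $0\le x^*-x\le KN^*\delta$ entrywise. The algorithm is not given $N^*$, and it reads only columns in $\operatorname{supp}x^*$.

Even without locality, this gives running time $m^{1+o(1)}$ for the following problems, when the input has size $m$ and the numerical parameters are polynomially bounded.

* **Optimal stopping and zero-sum stopping games.** The value satisfies $w=\min\{g',\max\{g,\ f+\beta Mw\}\}$, where $\beta<1$ and $g\le g'$. Optimal stopping is the case $g'\equiv\infty$. Take $x=w-g$, $A=\beta M$, $b=f+\beta Mg-g$ and $h=g'-g$. The dependence on $1/(1-\beta)$ enters only through $\lambda$.
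* **Box-constrained quadratic programs with a symmetric M-matrix.** The equation $x=F(x)$ is the optimality condition for minimizing $\frac12x^\top(I-A)x-b^\top x$ over $0\le x\le h$.

### 1.3 Results for PageRank

Let $0<\varepsilon\le1$ and $\Gamma_\varepsilon=\Gamma\big(2/\varepsilon,\ \log\frac4{\alpha\varepsilon}\big)$.

**Corollary 2.** On every weighted directed graph:

(a) An $\varepsilon$-approximate PPR vector $p$ with $d(\operatorname{supp}p)\le2/\varepsilon$ can be computed in expected time $\Gamma_\varepsilon/\varepsilon$.

(b) Fix residual thresholds $\theta\in\mathbb R^V_{\ge0}$ and $0<\delta\le 1$. Suppose some execution of Forward Push or Reverse Push reaches $R\le\theta$ after scanning $m_0\ge1$ distinct vertices and arcs. Then a pair $(p,R)$ satisfying the same push invariant, with $0\le R\le\theta+\delta$, can be computed in expected time $m_0\,\Gamma\big(m_0,\log\frac{8m_0}{\alpha\delta}\big)$.

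In the dynamic setting, graphs are unweighted and all out-degrees stay positive. Updates may be chosen adaptively.

**Theorem 3.**

(a) In a directed graph, an $\varepsilon$-approximate PPR vector for any source $s$ can be maintained explicitly after $\Gamma_\varepsilon/\varepsilon$ expected initialization time. Inserting or deleting an arc $(u,v)$ takes amortized expected time
$$\Gamma_\varepsilon\Big(1+\frac{\pi(s,u)}{\alpha\varepsilon d_u}\Big),$$
where $\pi$ and $d$ refer to the graph before the update.

(b) In an undirected graph, $\varepsilon$-approximate PPR vectors for **all** $n$ sources can be maintained explicitly in amortized expected time $\Gamma_\varepsilon\log n/(\alpha\varepsilon)$ per edge update. Initialization takes expected time $n\Gamma_\varepsilon\log n/\varepsilon$.

(c) For $\alpha\le1/2$ and $\varepsilon\le\alpha/400$, there is an arbitrarily long update sequence on which every algorithm for (b) changes $\Omega(1/(\alpha\varepsilon))$ stored entries per update.

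Summed over all sources, the bounds of [ZLG16] are $O(n/\alpha^2+1/(\alpha^2\varepsilon))$ per update and $O(n/(\alpha\varepsilon))$ for initialization.

### 1.4 Idea of the proof

One linear solve moves essentially all excess out of the explored set. We call this a *sweep*. It is the basic step of active-set methods [Cha70, WY26], but it may discover only one new vertex.

Between sweeps, we therefore spread the excess by a smaller recursive call, in which each vertex $v$ may keep an amount $c_v$. Alternating large solves with smaller recursive ones, and charging to quantities that can double only logarithmically often, also appears in the undirected algorithm of [LXYZ26].

Two new ingredients handle arbitrary M-matrices.

1. An *overlap inequality* says that the excess cannot keep returning under one fixed vector $c$ after successive sweeps.
2. The inequality uses a weighted norm that depends on the unexplored part of the graph. A doubling rule finds a suitable $c$ without knowing this norm.

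## 2. Legal vectors

The map $F$ is monotone and satisfies $F(y)-F(y')\le A(y-y')_+$. Its iterates from $0$ increase and are bounded by $(I-A)^{-1}b_+$, so they converge to a fixed point $x^*$.

Define the **active set** $S(x)=\operatorname{supp}x\cup\operatorname{supp}e(x)$. If $x$ is legal, then $r(x)\ge0$ on $S(x)$. Part (a) below is the standard comparison principle for M-matrices.

**Lemma 4.** Let $x$ be legal.

(a) $0\le x^*-x\le(I-A)^{-1}e(x)$, and $S(x)\subseteq\operatorname{supp}x^*$.

(b) If $z\ge0$ and $x+z$ is legal, then $S(x)\subseteq S(x+z)$ and $e(x+z)\le e(x)+Az-z$.

(c) Let $c\ge0$. Let $z$ be legal for the *shifted instance* $(r(x)-c,\ h-x)$, with excess $\hat e$ and active set $U$ in that instance. Then $x+z$ is legal, and
$$\hat e\le e(x+z)\le\hat e+c,\qquad U\subseteq S(x+z),\qquad c\,\mathbf 1_U\le e(x)+Az-z .$$

*Proof.* (a) The definitions give $x\le F(x)\le x+e(x)$. So $w=(x-x^*)_+$ satisfies $w\le Aw$. Hence $w\le A^iw\to0$, and $x\le x^*$. This argument applies to any fixed point in place of $x^*$, and fixed points are legal, so the fixed point is unique.

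Next,
$$x^*-x=F(x^*)-F(x)+F(x)-x\le A(x^*-x)+e(x),$$
which gives the upper bound. If $e_v(x)>0$, then $x^*_v\ge F(x)_v>x_v$.

(b) If $z_v>0$, then $x_v<h_v$ and $r_v(x+z)\ge0$. Therefore
$$e_v(x+z)\le r_v(x+z)\le e_v(x)+(Az-z)_v.$$
If $z_v=0$, the residual at $v$ increases by $(Az)_v$, so $e_v(x)\le e_v(x+z)\le e_v(x)+(Az)_v$. Both claims follow.

(c) The residual of $z$ in the shifted instance is $r(x+z)-c$. If $z_v>0$, then $r_v(x+z)\ge c_v\ge0$. If $z_v=0<x_v$, then $r_v(x+z)\ge r_v(x)\ge0$. So $x+z$ is legal.

The coordinate $z_v$ is at its upper bound exactly when $x_v+z_v$ is. This gives the first two claims. For $v\in U$ we have $x_v<h_v$, and so
$$c_v\le r_v(x+z)\le e_v(x)+(Az-z)_v.$$
Outside $U$, the right side is nonnegative by (b). ∎

## 3. The overlap inequality

The objects in this section are used only in the analysis. Fix a set $W\supseteq\operatorname{supp}x^*$ with at most $N$ vertices, and put $Q=NK$. Let $A_W$ be the principal submatrix on $W$, and define
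$$\mu^\top=\mathbf 1^\top(I-A_W)^{-1},\qquad P(v,w)=\frac{A_{wv}\,\mu_w}{\mu_v}\quad(v,w\in W).$$
Then $1\le\mu_v\le Q$. Since $\mu^\top A_W=\mu^\top-\mathbf 1^\top$, row $v$ of $P$ sums to $1-1/\mu_v\le1-1/Q$. Put
$$\langle\rho,f\rangle=\sum_{v\in W}\mu_v\rho_vf_v,\qquad|\rho|=\langle\rho,\mathbf 1\rangle .$$
We call $|\rho|$ the **mass** of a vector $\rho\ge0$. Note that $|\mathbf 1|\le NQ$, and that $\langle Az,f\rangle=\langle z,Pf\rangle$ whenever $z$ is supported on $W$.

**Lemma 5.** Let $x\le x'$ be legal. Let $f\ge0$ satisfy $Pf\le f$ on $\operatorname{supp}(x'-x)$. Then
$$\langle e(x'),f\rangle\le\langle e(x),f\rangle.$$
In particular, $|e(x')|\le|e(x)|$. Also, in Lemma 4(c) we have $|c\,\mathbf 1_U|\le|e(x)|$.

*Proof.* For $z=x'-x$ we have $\langle Az-z,f\rangle=\langle z,Pf-f\rangle\le0$. Apply Lemma 4(b). For the last two claims take $f=\mathbf 1$, using Lemma 4(c) for the last. ∎

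Call $x'$ an **$\eta$-sweep** of a legal vector $x$ if $x'$ is legal, $x'\ge x$, $\operatorname{supp}x'\subseteq S(x)$, and $e(x')\le\eta$ on $S(x)$.

**Lemma 6 (overlap inequality).** Let
$$x_1\le x_1'\le x_2\le\dots\le x_J\le x_J'\le x_{J+1}$$
be legal, where $x_t'$ is an $\eta$-sweep of $x_t$. Suppose one vector $c$ satisfies $e(x_t)\le c$ for all $t\le J$. Then, with $\ell=\ln(1+Q)$,
$$\sum_{t=1}^J|e(x_t)|\le 6\ell\,|c|+2\ell J\eta NQ .$$

*Proof.* Write $\rho_t=e(x_t)$ and $S_t=S(x_t)$. The sets $S_t\subseteq W$ increase with $t$.

Let $T_t(v)$ be the expected time until the substochastic chain $P$, started at $v$, dies or leaves $S_t$. Thus $T_t=1+PT_t$ on $S_t$, and $T_t=0$ elsewhere. We have $0\le T_t\le T_{t+1}\le Q$. The difference $D_t=T_{t+1}-T_t$ satisfies $PD_t=D_t$ on $S_t$, and it equals $T_{t+1}$ outside $S_t$.

Let $\varphi(y)=\ln(1+y)$, and define the potential
$$Z_t=\langle\rho_t,\varphi(T_t)\rangle.$$
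Since $\varphi$ is concave and $\varphi(0)=0$, Jensen's inequality gives $P\varphi(f)\le\varphi(Pf)$ for all $f\ge0$. Hence $P\varphi(T_{t+1})\le\varphi(T_{t+1})$ on $S_{t+1}$, and $P\varphi(D_t)\le\varphi(D_t)$ on $S_t$. Therefore
$$\begin{aligned}Z_{t+1}&\le\langle e(x_t'),\varphi(T_{t+1})\rangle\\&\le\langle e(x_t'),\varphi(D_t)\rangle+\ell\eta NQ\\&\le\langle\rho_t,\varphi(D_t)\rangle+\ell\eta NQ .\end{aligned}$$
The first and third steps are Lemma 5. The second holds because $T_{t+1}$ and $D_t$ differ only on $S_t$, where $e(x_t')\le\eta$.

On $S_t$ we have $T_{t+1}\ge1$, so $1+T_{t+1}/2\le\frac34(1+T_{t+1})$. Using concavity and $2\ln\frac43>\frac12$,
$$\varphi(D_t)+\varphi(T_t)\le2\varphi(T_{t+1}/2)\le2\varphi(T_{t+1})-\tfrac12\qquad\text{on }S_t .$$
The vector $\rho_t$ is supported on $S_t$ and is at most $c$. Also $\varphi(T_{t+1})\ge\varphi(T_t)$. It follows that
$$Z_{t+1}\le Z_t-\tfrac12|\rho_t|+2\big\langle c,\ \varphi(T_{t+1})-\varphi(T_t)\big\rangle+\ell\eta NQ .$$
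Sum over $t$. The terms containing $c$ telescope to at most $2\ell|c|$. Since $Z_1\le\ell|c|$ and $Z_{J+1}\ge0$, the lemma follows. ∎

## 4. The algorithm

Fix a guess $N\ge2$ for $N^*$ and an integer $L\ge1$. Using the top-level values of $e(0)$ and $\delta$, set
$$k=\lceil N^{1/L}\rceil,\qquad Q=NK,\qquad\Lambda=1+\Big\lceil\log\big((NQ)^{L+2}(1+\|e(0)\|_\infty/\delta)\big)\Big\rceil .$$
These parameters are shared by all recursive calls. The top-level call has budget $B=N$.

```
Solve(b, h, δ, B):
    x ← 0;   c₀ ← δ/(NQ);   η ← c₀/(8Λ)
    Test
    repeat Λ times:                          (a phase)
        c_v ← c₀ for all v                   (stored implicitly)
        repeat 100kΛ² times:                 (a round)
            x ← an η-sweep of x
            (z, flag) ← Solve(r(x) − c, h − x, c₀, B/k)
            U ← the active set of z in that call
            x ← x + z
            if flag = overflow: double c_v for every v in U
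            Test
    abort the whole computation

Test:
    if vol(S(x)) > B:    return (x, overflow) from Solve
    else if e(x) ≤ δ:    return (x, done) from Solve
```

A call with $B<1$ returns at its first test. So only calls at depths $0,\dots,L$ perform rounds.

By Lemma 4(c), every vector computed is legal for its instance, whatever the guess $N$. By Lemma 4(a) and (c), the solution of every recursive instance is supported inside the support of the top-level solution.

**Lemma 7.** If $N\ge N^*$, the algorithm does not abort, and the top-level call returns *done*.

*Proof.* Let $W$ be the support of the top-level solution. All calls use the same matrix $A$, so Section 3 applies to all of them with this $W$ and the same notion of mass.

The initial excess of a shifted instance is at most the caller's current excess. By Lemma 5, every excess vector in every call therefore has mass at most $E_0=NQ\|e(0)\|_\infty$. The tolerance shrinks by a factor $NQ$ per level. So the choice of $\Lambda$ gives $\ell\le\Lambda$, and $E_0\le2^{\Lambda-1}c_0$ in every call that performs rounds.

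Consider a phase of some call that runs to its end without returning. Let $E$ and $E'$ be the masses of the excess at its start and end. The test before the phase did not return and $\mu\ge1$, so $E>\delta$. We show that $E'<E/2$.

*Overflow rounds.* In such a round, Lemma 5 gives $|c\,\mathbf 1_U|\le E$ before the doubling. This has two consequences:

* The round increases $|c|$ by at most $E$.
* A coordinate is doubled only when $c_v\le E\le2^{\Lambda-1}c_0$, so it is doubled at most $\Lambda$ times in the phase.

Each such $U$ has volume greater than $B/k$. It lies in the active set at the end of the phase, which has volume at most $B$. Hence there are fewer than $k\Lambda$ overflow rounds. The final vector $c$ satisfies
$$|c|\le c_0NQ+k\Lambda E\le2k\Lambda E .$$

*The other rounds.* Let $x_1,\dots,x_{J+1}$ be the vectors at the ends of the rounds whose recursive call returned *done*. Then $J\ge99k\Lambda^2$. The vector $c$ only increases during the phase. So Lemma 4(c) gives $e(x_t)\le c+c_0\le2c$ for the final $c$.

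For $t\le J$, the round following $x_t$ begins with an $\eta$-sweep of $x_t$. Lemma 6, applied with $2c$, gives
$$JE'\le\sum_{t\le J}|e(x_t)|\le24k\Lambda^2E+J\delta/4 .$$
Thus $E'\le(\frac{24}{99}+\frac14)E<E/2$.

After $\Lambda$ such phases, the mass would be below $2^{-\Lambda}E_0<c_0\le\delta$, and the last test would have returned. So no call aborts. The top-level call cannot overflow, because $S(x)\subseteq W$. ∎

**Lemma 8.** Suppose a sweep in a call with budget $B$ takes expected time at most $\sigma B$, where $\sigma\ge1$. Then, for any guess $N$, the expected running time after the first test is at most $\sigma N^{1+1/L}\Lambda^{O(L)}$.

*Proof.* Each sweep follows a test that did not return, so it acts on a set of volume at most $B$. By induction, a call with budget $B$ returns a vector whose support has volume at most $B+2B/k\le2B$.

Store $x$, $Ax$ and the doubled entries of $c$ in search trees. An entry of a recursive instance can then be evaluated with $O(1)$ lookups per recursion level. The list of initial excesses passed to a recursive call has $O(B)$ entries. So a round costs $\sigma B\Lambda^{O(1)}$, counting the first test of its recursive call but not the rest of that call.

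There are at most $(100k\Lambda^3)^{i+1}$ rounds at depth $i$, each with $B=N/k^i$. The total cost is at most
$$\sigma Nk\,\Lambda^{O(1)}\sum_{i=0}^L(100\Lambda^3)^{i+1}.\qquad∎$$

## 5. Computing sweeps, and proof of Theorem 1

We use one external result. It is the M-matrix solver of Ahmadinejad, Jambulapati, Saberi and Sidford [AJSS19, Theorem 2], with its diagonally dominant subroutine supplied by Cohen et al. [CKK+18].

**Linear solver.** Let $A'\ge0$ be an $n\times n$ matrix with $m$ nonzeros and spectral radius below 1. Let $\kappa$ be a given bound on the $\ell_1$ and $\ell_\infty$ operator norms of $(I-A')^{-1}$. Given $f$ and $\xi\in(0,1)$, one can compute $y$ with
$$\|f-(I-A')y\|_2\le\xi\|f\|_2,$$
with constant success probability, in time $(m+n)\operatorname{polylog}(2n\kappa/\xi)$.

The inequality can be checked in linear time, so repeating until it holds makes the solver Las Vegas. For $A'=A_S$ with $S$ of size at most $N$, we may take $\kappa=Q$.

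**Lemma 9.** Let $x$ be legal, and suppose $S=S(x)$ has at most $N$ vertices. Put $r=r(x)|_S$, $g=(h-x)|_S$ and $\eta'=\eta/Q$. Suppose $y\in\mathbb R^S$ and $q=r+A_Sy-y$ satisfy
$$y\le g,\qquad q\ge0,\qquad q_v\le\eta'\ \text{ whenever }y_v<g_v.\tag{1}$$
Then $x+y_+$ is an $\eta$-sweep of $x$, where $y_+$ is extended by zero outside $S$.

*Proof.* Write $y=y_+-y_-$, and recall that $r\ge0$ and $g\ge0$. If $y_v<0$, then $y_v<g_v$, so
$$-y_v=q_v-r_v-(A_Sy)_v\le\eta'+(A_Sy_-)_v.$$
Thus $y_-\le\eta'(I-A_S)^{-1}\mathbf 1$, and so $A_Sy_-\le\eta'(Q-1)\mathbf 1$.

We have $x+y_+\le h$. On $S$, the residual of $x+y_+$ is
$$r+A_Sy_+-y_+=q+A_Sy_--y_- .$$
The left side is nonnegative where $y_v<0$, and the right side is nonnegative where $y_v\ge0$. So $x+y_+$ is legal.

If $v\in S$ and $(x+y_+)_v<h_v$, then $y_v<g_v$. The residual at $v$ is then at most $\eta'+\eta'(Q-1)=\eta$. ∎

**Proof of Theorem 1.** Try $N=2,4,8,\dots$ until the top-level call returns *done*. Such an answer is always correct. By Lemma 7 it is reached with $N\le2N^*$. The error bound and the claim about which columns are read follow from Lemma 4(a).

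Let $\lambda_N$ denote $\lambda$ with $N$ in place of $N^*$. For the guess $N$, choose
$$L=\Big\lceil\sqrt{\log N/\log\lambda_N}\Big\rceil.$$
This is nondecreasing in $N$, and $\Lambda=O(L\lambda)=\lambda^{O(1)}$. By Lemma 8, the total time over all guesses is $\sigma N^*\Gamma(N^*,\lambda)$. It remains to bound $\sigma$ by finding vectors $y$ that satisfy (1).

*Case 1: $h\equiv\infty$.* All recursive instances also have $h\equiv\infty$. Solve
$$(I-A_S)y=r-\tfrac{\eta'}2\mathbf 1$$
with error at most $\eta'/2$ in each equation. Then $0\le q\le\eta'$, so (1) holds.

Here $r$ equals the excess on $S$. By Lemma 5 its entries are at most $(N^*)^2K\|e(0)\|_\infty$, even when the guess is wrong. Thus $\log(1/\xi)=\lambda^{O(1)}$ suffices, and $\sigma=\lambda^{O(1)}$. This proves the theorem for $h\equiv\infty$.

*Case 2: general $h$.* At the start, replace $h$ by $\min\{h,H\}$, where $H=2K\|e(0)\|_1$. By Lemma 4(a), $x^*<H$. So this changes neither $x^*$, nor the legal vectors, nor their excesses. Now $g\le H$ in every sweep.

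To sweep, apply Case 1 with tolerance $\eta'$ to the matrix $A_S$ and the vector
$$b'=g-r-A_Sg+\eta'\mathbf 1\ \le\ (H+\eta')\mathbf 1 .$$
Let $z$ be the output, and put $y=g-z\le g$. The residual of $z$ is
$$b'+A_Sz-z=\eta'\mathbf 1-q.$$
Its excess is at most $\eta'$, so $q\ge0$. It is legal, so $q_v\le\eta'$ whenever $z_v>0$. This is (1).

Since $\log(2+H/\eta')=\lambda^{O(1)}$, we get $\sigma=\Gamma(N^*,\lambda)$. The product of two such factors has the same form. ∎

## 6. Static PageRank: proof of Corollary 2

For the forward problem take $A=(1-\alpha)M^\top$ and $K=1/\alpha$. Column $v$ lists the out-arcs of $v$. For $x\ge0$, put
$$p=\alpha x,\qquad R=\mathbf 1_s+Ax-x.$$
Multiplying $R$ by $\alpha(I-A)^{-1}$, and separately summing its coordinates, gives
$$\pi(s,\cdot)=p+\sum_vR_v\,\pi(v,\cdot),\qquad\sum_vR_v=1-\alpha\sum_vx_v\le1.\tag{2}$$

For the reverse problem take $A=(1-\alpha)M$, whose columns list in-arcs. With $p=\alpha x$ and $R=\mathbf 1_t+Ax-x$, we get the Reverse Push invariant
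$$\pi(\cdot,t)=p+\sum_v\pi(\cdot,v)R_v.$$

In both cases a push at $v$ increases $x_v$ and scans column $v$. Apply Theorem 1 with $h\equiv\infty$, and with $b=\mathbf 1_s-\theta$ or $b=\mathbf 1_t-\theta$. Then $r(x)=R-\theta$. A legal $x$ has $R\ge\theta$ on its support and $R\ge0$ elsewhere. The output also has $R\le\theta+\delta$.

For (a), take $\theta=\varepsilon d/2$ and $\delta=\varepsilon/2$. By (2), $d(\operatorname{supp}x^*)\le2/\varepsilon$, so $N^*\le4/\varepsilon$.

For (b), the push execution ends at some $\bar x\ge0$ with $r(\bar x)\le0$. Then $F(\bar x)\le\bar x$, so the iterates of $F$ from $0$ stay below $\bar x$. Hence $x^*\le\bar x$. The execution therefore pushed every vertex of $\operatorname{supp}x^*$, and $N^*\le m_0$. ∎

On an undirected graph, the forward instance with $\theta=\rho d$ is the optimality condition of $\ell_1$-regularized PageRank with parameter $\rho$, after rescaling the variables. So Theorem 1 also solves that problem to high accuracy, in time almost linear in the volume of the optimal support. This volume is $O(1/\rho)$.

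## 7. Dynamic PageRank: proof of Theorem 3

Use the forward notation of Section 6, and write $x_v=d_vy_v$. Then
$$R_w=\mathbf 1[w=s]+(1-\alpha)\sum_{v\to w}y_v-d_wy_w .$$
We maintain $x\ge0$ and the invariant
$$R\le\varepsilon d,\qquad R_v\ge\varepsilon d_v/4\ \text{ whenever }x_v>0.\tag{3}$$
It implies $R\ge0$, so $p$ is $\varepsilon$-approximate. By (2), it also implies $d(\operatorname{supp}x)\le4/\varepsilon$ and $x\le1/\alpha$. The output of Corollary 2(a) satisfies (3).

When an arc $(u,v)$ is inserted or deleted, we keep $y$ fixed, as in [ZLG16]. Only the residuals $R_u$ and $R_v$ change, each by at most $y_u$. For an undirected edge we change both arcs. We then restore (3).

Repairing at one fixed threshold could send a tiny amount of residual through a large saturated region after every update. To avoid this we use graded thresholds, an idea from list labeling [IKR81].

### 7.1 Potentials

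Choose an integer $D=O(\log\frac4{\alpha\varepsilon})$ with $D\ge2$ such that $\tau=\varepsilon/(4D)$ satisfies $2^{D-1}\tau\ge8/\alpha$. For $j=0,\dots,D$, the current state defines two instances.

* $I_j^+$ has $b=R-(\varepsilon-j\tau)d$ and $h\equiv\infty$. *Applying* a vector $z$ means $x\leftarrow x+z$.
* $I_j^-$ has $b=(\varepsilon/4+j\tau)d-R$ and $h=x$. *Applying* $z$ means $x\leftarrow x-z$.

Let $\Phi_j^\pm$ be the sum of the entries of the initial excess of $I_j^\pm$. Invariant (3) says that $\Phi_0^+=\Phi_0^-=0$. The excess of $z$ in $I_j^\pm$ is exactly the initial excess of the new $I_j^\pm$ after $z$ is applied.

We maintain these sums and the corresponding lists of vertices with positive excess. This takes $O(D)$ search-tree operations per changed coordinate.

**Lemma 10.** Fix a sign and $j<D$, and let $z^*$ be the solution of $I_j$. Then
$$\tau\, d(\operatorname{supp}z^*)\le\Phi_{j+1}.$$
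Suppose we apply a legal vector $z$ for $I_j$ whose excess is at most $\tau/4$. Then no potential of either sign increases. For the fixed sign, $\Phi_i$ becomes $0$ for all $i<j$, and $\Phi_j$ becomes at most one quarter of the old $\Phi_{j+1}$.

*Proof.* For $i\ge j$, the instance $I_j$ is obtained from $I_i$ as in Lemma 4(c), using the zero vector and $c=(i-j)\tau d$. The column sums of $A$ are at most 1, so $\sum_v(Aw-w)_v\le0$ for every $w\ge0$.

Summing the last inequality of Lemma 4(c), for $z^*$ and $i=j+1$, gives the first claim.

For $i\ge j$, Lemma 4(c) shows that $z$ is legal for $I_i$. By Lemma 4(b), $\Phi_i$ does not increase. For $i<j$, the residual in $I_i$ is lower than in $I_j$ by at least $\tau$, so the excess in $I_i$ vanishes. The excess in $I_j$ is supported on $\operatorname{supp}z^*$, so it sums to at most $\frac\tau4d(\operatorname{supp}z^*)\le\Phi_{j+1}/4$.

It remains to check the opposite sign. After a $+$ step, a vertex with $z_v>0$ has $R_v\ge3\varepsilon d_v/4$, so it contributes nothing to any $\Phi_i^-$. At every other vertex, $x_v$ is unchanged and $R_v$ has not decreased. After a $-$ step, a vertex with $z_v>0$ has $R_v\le\varepsilon d_v/2$, so it contributes nothing to any $\Phi_i^+$. At every other vertex, $R_v$ has not increased. ∎

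### 7.2 Repair

Just after an update, $\|R\|_1\le1+4/\alpha$ and $d(\operatorname{supp}x)\le4/\varepsilon+2$. Hence every potential is at most $8/\alpha$.

Process the sign $-$ first and then the sign $+$. If $\Phi_0=0$, do nothing. Otherwise $\Phi_1\ge\tau$. By the choice of $D$, some $j\in\{1,\dots,D-1\}$ has $\Phi_{j+1}\le2\Phi_j$. Solve $I_j$ by Theorem 1 with $\delta=\tau/4$, and apply the result. By Lemma 10, invariant (3) holds once both signs are processed.

By Lemma 10 again, the solved instance has
$$N^*\le2d(\operatorname{supp}z^*)\le4\Phi_j/\tau.$$
It also has $N^*=O(1/\varepsilon)$:

* For the sign $-$, we have $\operatorname{supp}z^*\subseteq\operatorname{supp}x$.
* For the sign $+$, we already have $R\ge0$. Applying $z^*$ would keep $R\ge0$ and give $R\ge3\varepsilon d/4$ on $\operatorname{supp}z^*$. The bound follows from (2).

So the step takes expected time $\Gamma_\varepsilon\Phi_j/\varepsilon$, where $\Gamma_\varepsilon$ absorbs the factors of $D$. It lowers
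$$\Psi=\sum_{j=0}^D(\Phi_j^++\Phi_j^-)$$
by at least $\Phi_j/2$. Thus **repairs cost $\Gamma_\varepsilon/\varepsilon$ per unit decrease of $\Psi$**. Initially $\Psi=O(D)$.

These bounds hold conditionally on any history, so adaptive updates are allowed.

### 7.3 The cost of an update

Say that an update to an out-arc of $u$ *affects* $s$ if $R_u\ge\varepsilon d_u/4$ before the update.

If it does not affect $s$, then $x_u=0$, so $x$ and $R$ do not change. The degree $d_u$ falls by at most half, so $R_u$ stays below all the upper thresholds. No potential changes.

If it affects $s$, each potential increases by at most $2y_u+\varepsilon$. By (2) and $\pi(u,u)\ge\alpha$, we have $\pi(s,u)\ge\alpha(x_u+R_u)$. Therefore
$$2y_u+\varepsilon\le\frac{2x_u+4R_u}{d_u}\le\frac{4\pi(s,u)}{\alpha d_u}.$$
This proves (a).

For (b), run the structure for every source. At each vertex $u$, keep the sources with $R_u\ne0$ in a search tree ordered by $R_u$. This lists the affected sources with $O(\log n)$ overhead per operation. The other sources need no work.

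For a source affected by either arc of $\{u,v\}$, each potential increases by at most
$$2y_u+2y_v+2\varepsilon\le\frac8\alpha\Big(\frac{\pi(s,u)}{d_u}+\frac{\pi(s,v)}{d_v}\Big).$$
The term $2\varepsilon$ also pays for visiting that source. Finally, as observed in [ZLG16], reversibility gives
$$\sum_s\frac{\pi(s,u)}{d_u}=\sum_s\frac{\pi(u,s)}{d_s}\le1 .$$
So the sum of $\Psi$ over all sources increases by $O(D/\alpha)$ per update. This proves (b).

### 7.4 The lower bound

Take a star with center $u$ and $a=\lfloor1/\alpha\rfloor$ leaves. Take a disjoint star with center $v$ and $a'=\lfloor1/(200\varepsilon)\rfloor\ge1/\alpha$ leaves. Alternately insert and delete the edge $\{u,v\}$.

Let $s$ be a leaf at $u$, and let $w$ be a leaf at $v$. When the edge is absent, $\pi(s,w)=0$.

When it is present, put $\beta=1-\alpha$ and $f_i=\pi(s,i)/(\alpha d_i)$. Then
$$d_if_i=\mathbf 1[i=s]+\beta\sum_{j\sim i}f_j.$$
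Eliminating the leaves gives
$$\big(1+a(1-\beta^2)\big)f_u=\beta+\beta f_v,\qquad\big(1+a'(1-\beta^2)\big)f_v=\beta f_u .$$
Since $1-\beta^2\le2\alpha$, we get $f_u\ge\beta/3$ and $f_v\ge\beta^2/(9\alpha a')$. Hence
$$\pi(s,w)=\alpha\beta f_v\ge\frac1{72a'}>2\varepsilon .$$
The stored estimate is always within $\varepsilon d_w=\varepsilon$ of $\pi(s,w)$, so it must change at every update. There are $aa'=\Omega(1/(\alpha\varepsilon))$ such pairs $(s,w)$. This proves (c). ∎

## 8. What remains open

The overhead $\Gamma$ is subpolynomial but not polylogarithmic. The question of [CWY26], whether time $\tilde O(1/\varepsilon)$ is achievable, is therefore not settled here. The lower bound in Theorem 3(c) concerns explicitly stored vectors, and does not cover structures that answer queries implicitly.
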